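\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\rc}{rc}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}

\title{Heat Kernels and an Asymptotic Answer to Klein's Resolvent Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
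We show that a compact K\"ahler space of nonnegative Ricci curvature with a faithful action of the alternating group $A_n$ has complex dimension at least $n-o(n)$. We deduce that a rational transformation must leave at least $n-o(n)$ parameters in the general equation of degree $n$, even if the square root of the discriminant is adjoined. Thus the essential dimensions of $S_n$ and $A_n$ over $\C$ are asymptotic to $n$. The previous lower bounds were asymptotic to $n/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

This article finds the leading term of the answer to Klein's resolvent problem for the equation $z^n+x_1z^{n-1}+\ldots+x_n=0$. Let $\ed(S_n)$ be the least number of parameters that remain in this equation after a rational transformation, and let $\ed(A_n)$ be the same number when the square root of the discriminant may be used (section \ref{section:klein} has the definitions). We prove that
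$$n-o(n)\leq \ed(A_n)\leq \ed(S_n)\leq n-3 .$$
The first inequality is the new one. The others are classical for $n\geq 5$.

Buhler and Reichstein \cite{BR} proved that $\ed(S_n)\geq\lfloor n/2\rfloor$ and $\ed(A_n)\geq 2\lfloor n/4\rfloor$. Burda \cite{Bur} showed that the least dimension of a space from which a covering over a torus can be induced is the rank of its monodromy group. From this he derived the same two bounds \cite[Theorems 17, 18]{Bur}, a local obstruction, and results on generic algebraic functions. Duncan's computation $\ed(S_7)=4$ \cite{Dun}, which rests on Prokhorov's classification of simple groups acting on rationally connected threefolds \cite{Pro1}, gives $\ed(S_n)\geq\lfloor (n+1)/2\rfloor$ for $n\geq 7$. To our knowledge this was the best lower bound. The expected value is $n-3$ (see \cite{ER}).

The constant $1/2$ is a limit of the general methods. An abelian subgroup of $S_n$ has rank at most $n/2$, so tori cannot detect more. Neither can an obstruction that survives all extensions of degree prime to some $p$, because the essential $p$-dimension of $S_n$ is $\lfloor n/p\rfloor$ \cite{MR}.

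Like Duncan, we use only that the variety to which the equation is reduced is rationally connected. In place of a classification we use curvature. The minimal model program leads to a Fano variety, which carries an invariant K\"ahler metric with $\Ric\geq0$. We study how well the heat kernel of this metric distinguishes a point from its images under $A_n$. This lets us recover the $n$ permuted objects from the geometry, and attach an independent tangent direction to almost every one of them.

Sections \ref{section:notations}--\ref{section:main} carry this out. Section \ref{section:translates} compares a heat kernel with its translates by means of entropy and characters. Section \ref{section:scale} shows that a 3-cycle stops being visible at about the same time at most points. Section \ref{section:main} proves the bound on the dimension (theorem \ref{theorem:main}).

Sections \ref{section:klein}--\ref{section:generic} contain the algebraic applications. In section \ref{section:klein} we treat rationally connected varieties and the universal algebraic function. The Fano varieties that occur there may be singular, and for them we rely on a theorem from the recent preprint of Guo, Song and Sturm \cite{GSS}. Section \ref{section:local} gives a local obstruction, and section \ref{section:generic} shows that a generic algebraic function of degree $n$ in $k$ variables needs $(1-o(1))\min(k,n)$ parameters.

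We do not prove that $\ed(S_n)=n-3$, and we give no explicit bound for the term $o(n)$. Remark \ref{remark:limit} explains why rational connectedness alone cannot give the exact value.

\section{Notations}
\label{section:notations}

\subsection{Spaces and group actions}

The condition $\mathrm{RCD}(0,N)$ is the standard extension to metric measure spaces of the condition ``$\Ric\geq 0$ and real dimension at most $N$''. We use it only through the facts in section \ref{section:heat}.

\begin{definition}
An \textbf{admissible space of dimension $d\geq1$} is a compact $\mathrm{RCD}(0,2d)$ space $M$ of total measure $1$, together with an open subset $M^\circ$ whose complement has zero measure and zero capacity. The set $M^\circ$ is required to be a connected K\"ahler manifold of complex dimension $d$, on which the distance is locally the Riemannian one and the measure is proportional to the volume. An \textbf{action} on $M$ is an action by isometries that preserve $M^\circ$ and its complex structure.
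\end{definition}

A compact connected K\"ahler manifold with $\Ric\geq0$ is admissible. The capacity condition guarantees that a bounded locally Lipschitz function on $M^\circ$ with square integrable gradient belongs to $W^{1,2}(M)$.

In sections \ref{section:translates}--\ref{section:main} the group $A_n$, $n\geq 6$, acts faithfully on an admissible space $M$. As our aim is a lower bound for $d$, we assume throughout that $d\leq n$.

We write $[n]=\{1,\ldots,n\}$, and $\Alt(B)$ for the alternating group on $B\subset[n]$. The letter $c$ always denotes a 3-cycle, $\av$ denotes the average over a finite set, and $C$ denotes an absolute constant that may change from line to line. Integrals are over $M$ unless limits are shown, and $\|\cdot\|$ is the norm of $L^2(M)$.

\subsection{The heat flow}
\label{section:heat}

The space $M$ is geodesic, and its Laplacian $\Delta$ has discrete spectrum and Lipschitz eigenfunctions. The kernel $p_t(x,y)$ of $P_t=e^{t\Delta}$ is positive, symmetric and Lipschitz, and it tends to $1$ as $t\to\infty$ \cite{JLZ}. We need the following known estimates.

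\begin{itemize}
\item[(H1)] At every point $|\nabla P_tf|^2\leq P_t|\nabla f|^2$ for Lipschitz $f$, and $2t|\nabla P_tf|^2\leq P_t(f^2)$ for bounded $f$. The gradient on the left may be read as the local Lipschitz constant \cite{AGS}.

\item[(H2)] If $f$ is $\ell$-Lipschitz, then $P_te^f\leq\exp(P_tf+\ell^2t)$. This follows from (H1) by differentiating $P_s\exp(P_{t-s}f)$ in $s$.

\item[(H3)] Let $p=p_t(x,\cdot)$ and $I(p)=\int|\nabla p|^2/p$. The Li--Yau and Harnack inequalities \cite{GM,Jia} and the Laplacian comparison theorem \cite{Gig1} give
$$I(p)\leq \frac dt,\qquad p_{t/2}(y,y)\leq 2^de^{\dist(x,y)^2/2t}p(y),\qquad \int\dist(x,\cdot)^2p\leq 4dt .$$

\item[(H4)] Call $f$ \textit{regular} if $f$ and $\Delta f$ are Lipschitz. Then $\|\Hess f\|\leq\|\Delta f\|$, with the Hilbert--Schmidt norm on the Hessian. If $f,f'$ are regular, then $\langle\nabla f,\nabla f'\rangle$ lies in $W^{1,2}(M)$ and is differentiated by the usual rule \cite{Gig2}.
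\end{itemize}

The dimension appears only in (H3).

\section{A heat kernel and its translates}
\label{section:translates}

\subsection{Distance, overlap and information}

Fix $x\in M$ and $t>0$, and put $p=p_t(x,\cdot)$. The group acts on functions by $(gf)(y)=f(g^{-1}y)$, so that $gp=p_t(gx,\cdot)$. For a subgroup $H$ write $f^H=\av_{h\in H}hf$. Let $D(p\,\|\,q)=\int p\log(p/q)$ be the relative entropy. We define
$$\delta_g(x,t)=\frac12\int|p-gp|,\qquad a_g(x,t)=\int\sqrt{p\cdot gp},\qquad J_H(x,t)=D(p\,\|\,p^H).$$
Thus $J_H$ is the information about a uniformly random $h\in H$ contained in one sample from $hp$. The averages of $\delta_c$ and $a_c$ over all 3-cycles are denoted by $\bar\delta$ and $\bar a$.

\begin{example}
Let $M=(\mathbf{P}^1)^n$, so that a point is a configuration of $n$ particles on a sphere. Then $\delta_{(i\,j\,l)}(x,t)$ is small when the particles $i,j,l$ are much closer to each other than $\sqrt t$. For any fixed $t$ this holds for a positive fraction of all triples. Corollary \ref{corollary:close} will establish the same property for a general $M$.
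\end{example}

\begin{lemma}
\label{lemma:information}
Let $K\subset H$ be subgroups of $A_n$.
\begin{itemize}
\item[(a)] The difference $J_H-J_K$ equals $D(p^K\|\,p^H)$ and lies between $0$ and $\log[H:K]$. It is Lipschitz in $x$ with constant $[H:K]/\sqrt t$.
\item[(b)] The function $J_H$ is Lipschitz in $x$ with constant $\sqrt{d/t}$.
\item[(c)] If $t\leq t'$, then $J_H(x,t)\leq J_H(x,t')+d\log(t'/t)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $L=\log(p^K/p^H)$ is Lipschitz and $K$-invariant, and it satisfies $(e^L)^H=1$ and $e^L\leq[H:K]$. So $J_H-J_K=\int pL=\int p^KL$, which gives the first assertion of (a).

Keep $L$ fixed and let $q=p_t(x',\cdot)$. Since $\int q^He^L=1$, Jensen's inequality gives $P_tL(x')=\int q^KL\leq D(q^K\|\,q^H)$. Hence the continuous function $J_H-J_K$ lies above $P_tL$ and touches it at $x$. As $M$ is geodesic, a bound for $|\nabla P_tL|(x)$ that holds for every $x$ is a Lipschitz constant for $J_H-J_K$. By (H1),
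$$2t|\nabla P_tL|^2(x)\leq\int p^KL^2=\int p^He^LL^2\leq[H:K]^2 ,$$
which proves (a). For trivial $K$, (H1) and (H3) give
$$|\nabla P_tL|^2(x)\leq\int p|\nabla L|^2=I(p)-I(p^H)\leq d/t ,$$
which proves (b). Finally $J_H=\int p\log p-\int p^H\log p^H$, and both $p$ and $p^H$ solve the heat equation. So $-\partial_tJ_H=I(p)-I(p^H)\leq d/t$, which proves (c).
\end{proof}

\begin{lemma}
\label{lemma:overlap}
The function $\delta_g$ is $t^{-1/2}$-Lipschitz in $x$, and
$$\delta_{gh}\leq\delta_g+\delta_h,\qquad 1-\delta_g\leq a_g\leq1,\qquad J_H\leq 2|H|\max_{g\in H}\delta_g .$$
Moreover, if $t'\geq2t$, then
\begin{equation}
\label{eq:overlap}
a_g(x,t)\leq\exp\Big(-\frac{t'}{4t}\,\delta_g(x,t')^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
By (H1), $\int|p_t(x,\cdot)-p_t(x',\cdot)|\leq\dist(x,x')/\sqrt{2t}$, which gives the Lipschitz bound. Subadditivity is the triangle inequality, and $1-\delta_g=\int\min(p,gp)\leq a_g\leq 1$. The ratio $r=p/p^H$ is at most $|H|$, so $r\log r\leq|H|\,|r-1|$. Integrating this against $p^H$ gives the bound on $J_H$.

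Write $\delta=\delta_g(x,t')$ and choose $f$ with $|f|\leq1$ and $P_{t'}f(x)-P_{t'}f(gx)=2\delta$. The function $w=P_{t'-t}f$ is $(t')^{-1/2}$-Lipschitz. By the Cauchy--Schwarz inequality and (H2), for every $\lambda>0$,
$$a_g(x,t)\leq\big(P_te^{-\lambda w}(x)\cdot P_te^{\lambda w}(gx)\big)^{1/2}\leq\exp(-\lambda\delta+\lambda^2t/t').$$
Take $\lambda=\delta t'/2t$.
\end{proof}

\subsection{Information and representations}

Decompose the unit vector $\psi=\sqrt p\in L^2(M)$ into its isotypic components $\psi_\rho$, where $\rho$ runs over the set $\Irr H$ of irreducible complex representations of $H$. Put
$$\Lambda_H(x,t)=\sum_\rho\|\psi_\rho\|^2\log\dim\rho .$$
Let $\bar\Lambda_k$ be the average of $\Lambda_{\Alt(B)}$ over all $k$-element sets $B\subset[n]$.

\begin{lemma}
\label{lemma:entropy}
We have $\Lambda_H\leq J_H+3d$ and $J_H\leq2\Lambda_H+\log|\Irr H|$.
\end{lemma}

\begin{proof}
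Let $\sigma$ be the average over $h\in H$ of the orthogonal projections onto the vectors $h\psi$, and let $S=-\Tr\sigma\log\sigma$. By Schur's lemma $\sigma$ is the direct sum of operators $\|\psi_\rho\|^2(\mathrm{Id}_\rho/\dim\rho)\otimes\sigma_\rho$, where $\sigma_\rho\geq0$ has trace $1$ and rank at most $\dim\rho$. Therefore
$$\Lambda_H\leq S\leq2\Lambda_H+\log|\Irr H| .$$
Holevo's inequality \cite{Hol} says that a measurement of a random pure state yields at most as much information about it as the entropy of the average state. For the measurement of position it reads $J_H\leq S$.

It remains to show that $S\leq J_H+3d$. We follow the method of Frank and Lieb \cite{FL}. Let $U(y)=\log(p_{t/2}(y,y)/p^H(y))$, a bounded $H$-invariant function, and let $\mathcal L=-\frac t2\Delta+U$. By the Golden--Thompson inequality
$$\Tr e^{-\mathcal L}\leq\Tr(P_{t/2}\,e^{-U})=\int p^H=1 .$$
The Gibbs inequality $S\leq\Tr\sigma\mathcal L+\log\Tr e^{-\mathcal L}$ now gives
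$$S\leq\frac t2\int|\nabla\psi|^2+\int pU=\frac t8I(p)+\int p(y)\log\frac{p_{t/2}(y,y)}{p(y)}\,dy+J_H .$$
By (H3) the first two terms add up to at most $d/8+d\log2+2d\leq3d$.
\end{proof}

\begin{lemma}
\label{lemma:characters}
For $5\leq k\leq n$ and all $x,t$,
$$\bar\Lambda_k\leq(k\bar\delta+C)\log k,\qquad \bar a\geq C^{-1}e^{-3\bar\Lambda_k/k}-C/k .$$
\end{lemma}

\begin{proof}
An irreducible representation $\rho$ of $A_k$ is the restriction of an irreducible representation $\lambda$ of $S_k$, or one half of it. The average of the 3-cycles acts on it by a scalar $r$, given by the formula of Frobenius (see \cite{Ing})
$$\frac{k(k-1)(k-2)}3\,r=\Sigma-\frac{k(k-1)}2,\qquad \Sigma=\sum_{(i,j)\in\lambda}(j-i)^2 .$$
Let $b$ be the larger of the lengths of the first row and the first column of $\lambda$. This row or column alone gives $\Sigma\geq(b-1)^3/3$. An arm or a leg of length $l$ of a diagonal box contributes $1^2+\ldots+l^2\leq lb^2/3$, so $\Sigma\leq kb^2/3$. Hence
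$$(b/k)^3-C/k\leq r\leq b/k+C/k .$$
All hooks have length at most $2b$, and a standard tableau is determined by its entries outside the longest row or column. So $(k/2eb)^k\leq\dim\lambda\leq k^{k-b}$. It follows that
$$\log\dim\rho\leq(k(1-r)+C)\log k,\qquad r\geq C^{-1}(\dim\rho)^{-3/k}-C/k .$$
Average these inequalities with the weights $\|\psi_\rho\|^2$ and then over $B$. Since $a_c=\langle c\psi,\psi\rangle$, the average of $r$ is $\bar a$. To finish, use $1-\bar a\leq\bar\delta$ in the first inequality and Jensen's inequality in the second.
\end{proof}

\subsection{Passing to a smaller time}

A \textit{$k$-packing} is a collection $\mathcal P$ of $m=\lfloor n/k\rfloor$ disjoint $k$-element subsets of $[n]$. For $\mathcal S\subset\mathcal P$ put $H_{\mathcal S}=\prod_{B\in\mathcal S}\Alt(B)$. Note that $d\leq 2km$.

\begin{corollary}
\label{corollary:growth}
For $5\leq k\leq n$ and $t\leq t'$,
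\begin{gather}
\bar\Lambda_k(x,t)\leq\frac1m\av_{\mathcal P}J_{H_{\mathcal P}}(x,t)+6k,\label{eq:packing}\\
\bar\Lambda_k(x,t)\leq2\bar\Lambda_k(x,t')+2k\log(t'/t)+7k.\label{eq:growth}
\end{gather}
\end{corollary}

\begin{proof}
The irreducible representations of $H_{\mathcal P}$ are tensor products. Hence $\Lambda_{H_{\mathcal P}}=\sum_{B\in\mathcal P}\Lambda_{\Alt(B)}$ and $|\Irr H_{\mathcal P}|\leq2^{km}$. The first inequality of lemma \ref{lemma:entropy}, averaged over $\mathcal P$, gives \eqref{eq:packing}. To get \eqref{eq:growth}, apply lemma \ref{lemma:information}(c) and then the second inequality of lemma \ref{lemma:entropy} at time $t'$.
\end{proof}

\begin{corollary}
\label{corollary:descent}
There is an absolute constant $\theta_0>0$ with the following property. Let $0<\theta\leq\theta_0$ and $n\geq\theta^{-15}$, and suppose that $\bar\delta(x,t)\leq1/\log(1/\theta)$. Then $\delta_c(x,\theta t)\leq\theta^{1/3}$ for at least a fraction $\theta^{13}$ of all 3-cycles.
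\end{corollary}

\begin{proof}
Take $k=\lceil\theta^{-14}\rceil$. Lemma \ref{lemma:characters} gives $\bar\Lambda_k(x,t)\leq Ck$, so by \eqref{eq:growth} we have $\bar\Lambda_k(x,\theta^2t)\leq Ck+4k\log(1/\theta)$. By lemma \ref{lemma:characters} again, for small $\theta$,
$$\bar a(x,\theta^2t)\geq C^{-1}\theta^{12}-C\theta^{14}\geq2\theta^{13}.$$
Thus $a_c(x,\theta^2t)\geq\theta^{13}$ for at least a fraction $\theta^{13}$ of the 3-cycles. For these \eqref{eq:overlap} gives $\delta_c(x,\theta t)^2\leq52\,\theta\log(1/\theta)\leq\theta^{2/3}$.
\end{proof}

\section{The time scale of a 3-cycle}
\label{section:scale}

A 3-cycle might conceivably move one part of $M$ much farther than another. The next lemma excludes this in the sense that we need. Uniformity of this kind plays a role in the work of Kapovitch and Wilking \cite{KW}. We need constants that do not depend on the dimension, and we get them from the Pohozaev identity for a Ginzburg--Landau functional.

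\begin{lemma}
\label{lemma:scale}
There is a number $T>0$ such that every 3-cycle $c$ has the following properties.
\begin{itemize}
\item[(a)] If $t\geq T$ and $f:M\to[-1,1]$ is $t^{-1/2}$-Lipschitz, then $\|f-cf\|^2\leq12(T/t)^{1/40}$.
\item[(b)] If $t\leq T$, then $\int a_c(x,t)\,dx\leq C(t/T)^{1/40}$.
\end{itemize}
\end{lemma}

\begin{proof}
All 3-cycles are conjugate, so we fix one. Let $\zeta=e^{2\pi i/3}$ and
$$E(t)=\inf\int\Big(t|\nabla w|^2+(1-|w|^2)^2\Big),$$
where $w$ runs over the complex functions in $W^{1,2}(M)$ with $w\circ c=\zeta w$. The function $E$ is concave and nondecreasing, with values in $[0,1]$. The fixed set of $c$ has measure zero, so there is a measurable $w$ of modulus $1$ with $w\circ c=\zeta w$. Smoothing it by the heat flow shows that $E(t)\to0$ as $t\to0$. Every competitor has mean zero, so by the spectral gap $E$ is positive and $E(t)=1$ for large $t$. Define $T$ by $E(T)=1/2$.

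By truncation and compactness the infimum is attained at some $w$ with $|w|\leq1$. It satisfies $t\Delta w=-2(1-|w|^2)w$, so $|\Delta w|\leq1/t$. Applying (H1) to $w=P_tw-\int_0^tP_s\Delta w\,ds$ gives $t|\nabla w|^2\leq9/2$. In particular $w$ is regular. Put
$$W=(1-|w|^2)^2,\qquad e=t|\nabla w|^2+W,\qquad \kappa=\int t|\nabla w|^2=2\int(1-|w|^2)|w|^2 .$$
For real regular functions $f,\phi$, integration by parts gives
$$2\int\Hess\phi(\nabla f,\nabla f)=\int|\nabla f|^2\Delta\phi-2\int\Delta f\,\langle\nabla f,\nabla\phi\rangle .$$
Sum this over the real and imaginary parts $f$ of $w$ and use the equation for $w$. We get
$$\int e\,\Delta\phi=2t\sum_f\int\Hess\phi(\nabla f,\nabla f)\leq2\,\big\|t|\nabla w|^2\big\|\,\|\Delta\phi\|$$
by (H4). The functions $\Delta\phi$ are dense among the functions of mean zero, and $\int e=E$. Hence $\int e^2-E^2\leq4\|t|\nabla w|^2\|^2\leq18\kappa$. On the other hand $W(1-W)\leq2(1-|w|^2)|w|^2$, so $\int e^2\geq\int W^2\geq\int W-\kappa=E-2\kappa$. Wherever $E$ is differentiable we have $tE'(t)=\kappa$, and therefore
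$$E(1-E)\leq20\,tE' .$$
Integrating, we find $E(t)\leq(t/T)^{1/20}$ for $t\leq T$ and $1-E(t)\leq(T/t)^{1/20}$ for $t\geq T$. Rescale the metric so that $T=1$.

(a) Let $w$ now be the component of $f$ that satisfies $w\circ c=\zeta w$. Then $|w|\leq1$, $\int|\nabla w|^2\leq1/t$ and $\|f-cf\|^2=6\|w\|^2$. Using $w$ as a competitor gives
$$1-t^{-1/40}\leq E(\sqrt t)\leq t^{-1/2}+1-\|w\|^2 .$$

(b) We may assume that $\tau=\sqrt t\leq1/20$. Let $w$ be a minimizer for $E(\tau)$. Outside a set of measure $4\tau^{1/20}$ we have $|w|\geq0.7$, and hence $|P_{\tau/10}w|\geq0.6$. At such a point
$$\delta_c(x,\tau/10)\geq\tfrac12|1-\zeta|\,|P_{\tau/10}w(x)|\geq\tfrac12 ,$$
and \eqref{eq:overlap} gives $a_c(x,t)\leq e^{-1/(160\tau)}$.
\end{proof}

From now on the metric is scaled so that $T=1$. Part (a) concerns one function at a time, while $\delta_c(x,t)$ is computed by a test function that depends on $x$. To pass from one to the other we use the rest of the group.

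\begin{lemma}
\label{lemma:mixing}
For $1\leq t\leq n$ we have $\int\bar\delta(x,t)\,dx\leq Ct^{-1/1800}$.
\end{lemma}

\begin{proof}
Any two 3-cycles are conjugate in a copy of $A_6$, hence by a product of boundedly many 3-cycles. Also $\delta_{gcg^{-1}}(gx,s)=\delta_c(x,s)$. So lemma \ref{lemma:scale}(a), applied to $\delta_c(\cdot,s)$, gives
\begin{equation}
\label{eq:variance}
\int\av_c\big(\delta_c(x,s)-\bar\delta(x,s)\big)^2dx\leq Cs^{-1/40}\qquad(s\geq1).
\end{equation}
Put $\theta=t^{-1/600}$ and $t_j=\theta^{-j}t$. We may assume that $t$ is so large that $\theta\leq\min(\theta_0,1/2)$ and $2\theta^{1/3}\leq1/\log(1/\theta)$.

Suppose that $\bar\delta(x,t)>2\theta^{1/3}$. Since $\bar\delta(x,t_j)\to0$, there is $j\geq0$ with
$$\bar\delta(x,t_{j+1})\leq2\theta^{1/3}<\bar\delta(x,t_j).$$
By corollary \ref{corollary:descent}, at least a fraction $\theta^{13}$ of the numbers $\delta_c(x,t_j)$ are at most $\theta^{1/3}$. So the integrand in \eqref{eq:variance} is at least $\theta^{14}$ for $s=t_j$. The set of such $x$ therefore has measure at most $C\theta^{-14}\sum_jt_j^{-1/40}\leq C\theta$. Thus $\int\bar\delta\leq2\theta^{1/3}+C\theta$.
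\end{proof}

We will use the lemma in two forms.

\begin{corollary}
\label{corollary:close}
For all $t,\eta,\eps>0$ there is $\alpha=\alpha(t,\eta,\eps)>0$ such that the following holds for large $n$. For all $x$ outside a set of measure $\eps$, at least a fraction $\alpha$ of the 3-cycles satisfy $\delta_c(x,t)\leq\eta$.
\end{corollary}

\begin{proof}
For small $\theta$ and large $n$, the set where $\bar\delta(x,t/\theta)>1/\log(1/\theta)$ has measure at most $C(\theta/t)^{1/1800}\log(1/\theta)$. Choose $\theta\leq\min(\theta_0,\eta^3,t)$ so that this is at most $\eps$, and apply corollary \ref{corollary:descent}.
\end{proof}

\begin{corollary}
\label{corollary:block}
For all $s,\eps>0$ there is $K_0=K_0(s,\eps)$ such that every set $\Omega\subset[n]$ of size $K\geq K_0$ satisfies $\int J_{\Alt(\Omega)}(x,s)\,dx\leq\eps K\log K$.
\end{corollary}

\begin{proof}
By lemma \ref{lemma:entropy} and symmetry the integral is at most $2\int\bar\Lambda_K(x,s)\,dx+K$. Apply \eqref{eq:growth} with $t'=\log K$. By lemmas \ref{lemma:characters} and \ref{lemma:mixing}, $\int\bar\Lambda_K(x,t')\,dx\leq CK(\log K)^{1-1/1800}$. The remaining terms are $O(K\log\log K)$.
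\end{proof}

\section{Alternating groups acting on K\"ahler spaces}
\label{section:main}

We can now turn to the main geometric result.

\begin{theorem}
\label{theorem:main}
For every $\gamma>0$ there is $n_0$ with the following property. If $n\geq n_0$ and $A_n$ acts faithfully on an admissible space of dimension $d$, then $d\geq(1-\gamma)n$.
\end{theorem}

Consider a sequence of actions with $n\to\infty$ and $d\leq n$. The symbols $o$ and $O$ refer to this sequence, all other parameters being fixed. Constants written $C_\eps$ depend only on $\eps$. A family of functions $f_B$ indexed by subsets of $[n]$ is \textit{equivariant} if $f_{gB}(gx)=f_B(x)$.

We first construct equivariant functions whose gradients are rarely small, and are almost orthogonal for disjoint sets $B$. Then we estimate the dimension of the span of these gradients.

\subsection{Functions with almost orthogonal gradients}

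\begin{lemma}
\label{lemma:shapley}
There is an absolute constant $k\geq5$ with the following property. For every $\eps>0$ there is $\alpha>0$ such that for large $n$ there is an equivariant family $h_B:M\to[0,1]$, indexed by the $k$-element sets, for which:
\begin{itemize}
\item[(a)] each $h_B$ is $C_\eps$-Lipschitz;
\item[(b)] $\av_B|h_B(x)-h_B(x')|\leq C_\eps n^{-1/4}(1+\dist(x,x'))$ for all $x,x'$;
\item[(c)] each $h_B$ equals $0$ or $1$ outside a set of measure $\eps$;
\item[(d)] $\alpha\leq\av_Bh_B\leq1-\alpha$ outside a set of measure $2\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By lemma \ref{lemma:characters}, $\bar a\leq1/k$ implies $\bar\Lambda_k\geq\frac k3\log(k/C)$. Fix $k$ so large that this is at least $6k+2$, and put $L=\log|A_k|$. By lemma \ref{lemma:scale}(b) there is $t=t(\eps)$ such that $\bar a(x,t)\leq1/k$ outside a set of measure $\eps$. All quantities below are taken at this time $t$.

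Fix a $k$-packing $\mathcal P$ and put $F(\mathcal S)=J_{H_{\mathcal S}}$ for $\mathcal S\subset\mathcal P$. For $B\notin\mathcal S$, lemma \ref{lemma:information}(a) gives
$$F(\mathcal S\cup\{B\})-F(\mathcal S)=D\big(p^{H_{\mathcal S}}\,\|\,p^{H_{\mathcal S\cup\{B\}}}\big)\in[0,L].$$
This increment does not increase when $\mathcal S$ grows. Indeed, the factors of $H_{\mathcal P}$ commute, and averaging both arguments over a further factor cannot increase relative entropy.

We divide $F(\mathcal P)$ among the sets $B$ according to the Shapley value, in Owen's integral form \cite{Owe}. For $\mathbf q\in[0,1]^{\mathcal P}$ let $f(\mathbf q)$ be the expectation of $F(\mathcal S)$ when each $B$ is put into $\mathcal S$ independently with probability $q_B$. The partial derivatives $\partial_Bf$ lie in $[0,L]$ and are nonincreasing in each variable. Define
$$s_B^{\mathcal P}=\int_0^1\partial_Bf(q\mathbf 1)\,dq,\qquad u_B=\av_{\mathcal P\ni B}s_B^{\mathcal P}.$$
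The family $u_B$ is equivariant, and $0\leq u_B\leq J_{\Alt(B)}\leq L$. Each $u_B$ is an average of increments of $F$, so it is $C_\eps$-Lipschitz by lemma \ref{lemma:information}(a).

We check (b) for $u_B$. For $\mathcal S\subset\mathcal P$ and $\beta=n^{-1/4}$ put
$$\Phi=\frac1\beta\int_0^{1-\beta}\big(f(q\mathbf 1+\beta\mathbf 1_{\mathcal S})-f(q\mathbf 1)\big)\,dq .$$
The integrand lies between $\beta\sum_{B\in\mathcal S}\partial_Bf((q+\beta)\mathbf 1)$ and $\beta\sum_{B\in\mathcal S}\partial_Bf(q\mathbf 1)$. So $0\leq\sum_{B\in\mathcal S}s^{\mathcal P}_B-\Phi\leq\beta Lm$. By lemma \ref{lemma:information}(b), $\Phi$ is Lipschitz in $x$ with constant $2\beta^{-1}\sqrt{n/t}$. Given $x$ and $x'$, apply this to the set $\mathcal S$ of those $B$ for which $s^{\mathcal P}_B(x)\geq s^{\mathcal P}_B(x')$, and to its complement. We obtain
$$\frac1m\sum_{B\in\mathcal P}|s^{\mathcal P}_B(x)-s^{\mathcal P}_B(x')|\leq2\beta L+\frac{4\sqrt{n/t}}{\beta m}\dist(x,x').$$
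Averaging over $\mathcal P$ gives (b) for $u_B$.

Next we show that $u_B$ takes both large and small values. We have $\sum_{B\in\mathcal P}s^{\mathcal P}_B=F(\mathcal P)$, so \eqref{eq:packing} gives $\av_Bu_B\geq\bar\Lambda_k-6k\geq2$ outside a set of measure $\eps$. There $u_B\geq1$ for at least a fraction $1/L$ of the sets $B$.

Call a 3-cycle short at $x$ if $\delta_c(x,t)\leq(2\,k!)^{-2}$. By corollary \ref{corollary:close}, outside a set of measure $\eps$ at least a fraction $\alpha_0=\alpha_0(\eps)$ of the 3-cycles are short. Choose $a\neq b$ at random, and then independent $i_1,\ldots,i_{k-2}$ different from $a,b$. By Jensen's inequality all the cycles $(a\,b\,i_j)$ are short with probability at least $\alpha_0^{k-2}$. With probability $1-o(1)$ the $k$ indices are distinct, and then these cycles generate $\Alt(B)$, where $B$ is the set of the indices. Every element of $\Alt(B)$ is a word of length at most $k!$ in them. If they are all short, lemma \ref{lemma:overlap} gives $J_{\Alt(B)}\leq1/2$. So $u_B\leq1/2$ for at least a fraction $\alpha_0^{k-2}/2$ of the sets $B$.

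Divide $[1/2,1]$ into $\lceil1/\eps\rceil$ equal intervals. The distribution of $u_B$ does not depend on $B$, and it gives measure at most $\eps$ to the interior of one of them. Let $\phi$ be the continuous function that is $0$ to the left of this interval, $1$ to the right of it and linear on it. The functions $h_B=\phi(u_B)$ have all the required properties.
\end{proof}

\begin{lemma}
\label{lemma:gradients}
Let $k$ be as in lemma \ref{lemma:shapley}. For every $\eps>0$ there is $\eta>0$ such that for large $n$ there is an equivariant family of regular functions $v_B$, indexed by the $k$-element sets, for which:
\begin{itemize}
\item[(a)] $|\nabla v_B|\leq1$ and $\|\Hess v_B\|\leq1$;
\item[(b)] $\av_B|dv_B(e)|\leq C_\eps n^{-1/4}$ for every unit tangent vector $e$ of $M^\circ$;
\item[(c)] $|\nabla v_B|^2\geq\eta$ outside a set of measure $7\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
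For $\tau\geq1$ consider the operator $\mathcal R=(1-\tau\Delta)^{-1}=\int_0^\infty e^{-s}P_{\tau s}\,ds$. It preserves positivity, constants and integrals. By (H1) it does not increase Lipschitz constants, and $\mathcal Rf$ is $2\tau^{-1/2}\sup|f|$-Lipschitz. Put $v_B=\mathcal Rh_B$. Since $|h_B-\frac12|\leq\frac12$, the function $v_B$ is $\tau^{-1/2}$-Lipschitz. The function $\Delta v_B=(v_B-h_B)/\tau$ is $C_\eps$-Lipschitz and bounded by $1$. With (H4) this gives (a).

Let $U=\av_B\pm h_B$, with any fixed choice of signs, and let $\kappa=C_\eps n^{-1/4}$ be as in lemma \ref{lemma:shapley}(b). The function $\inf_{x'}(U(x')+\kappa\dist(x,x'))$ is $\kappa$-Lipschitz and differs from $U$ by at most $\kappa$. So $\mathcal RU$ is $3\kappa$-Lipschitz. As the signs are arbitrary, (b) follows.

Apply $\mathcal R$ to the indicator function of the exceptional set in lemma \ref{lemma:shapley}(d). The result exceeds $1/2$ on a set of measure at most $4\eps$. Outside this set $\bar v=\av_Bv_B$ lies in $[\alpha/2,1-\alpha/2]$. One $k$-element set is carried to any other by at most $k$ 3-cycles, so lemma \ref{lemma:scale}(a) gives $\|v_B-\bar v\|\leq C\tau^{-1/80}$. Fix $\tau=\tau(\eps)$ so that $|v_B-\bar v|\leq\alpha/4$ outside a set of measure $\eps$. By lemma \ref{lemma:shapley}(c),
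\begin{equation}
\label{eq:laplacian}
|\Delta v_B|\geq\alpha/4\tau\quad\text{outside a set of measure }6\eps .
\end{equation}

Write $v=v_B$. For small $\eta>0$ let $\chi(r)$ be $1$ for $r\leq\eta$, $0$ for $r\geq\sqrt\eta$, and linear in $\log r$ in between. Then $|r\chi'(r)|\leq2/\log(1/\eta)$. Evaluating $\chi$ and $\chi'$ at $|\nabla v|^2$ and integrating by parts, we get
\begin{align*}
\int\chi\,(\Delta v)^2&=-\int\chi\,\langle\nabla\Delta v,\nabla v\rangle-2\int\chi'\,\Delta v\,\Hess v(\nabla v,\nabla v)\\
&\leq C_\eps\eta^{1/4}+4/\log(1/\eta).
\end{align*}
Choose $\eta$ so that the right side is at most $\eps(\alpha/4\tau)^2$. Then \eqref{eq:laplacian} implies (c).
\end{proof}

\subsection{From almost orthogonality to independence}

A space of small dimension can contain very many almost orthogonal vectors. The next lemma shows that equivariance and a bound on derivatives give much more than pairwise almost orthogonality.

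\begin{lemma}
\label{lemma:diagonal}
Fix $l\geq1$, and let $I\subset[n]$ have a complement of bounded size. Let $\xi_B$, where $B$ runs over the $l$-element subsets of $I$, be locally Lipschitz sections of a Hermitian vector bundle with a unitary connection over $M^\circ$. Let $\Gamma$ be their Gram matrix. Suppose that:
\begin{itemize}
\item $\Gamma_{gB,gB'}(gx)=\Gamma_{B,B'}(x)$ for $g\in\Alt(I)$;
\item $\sup|\xi_B|$ and $\int|\nabla\xi_B|^2$ are bounded independently of $n$ and $B$;
\item $\int|\Gamma_{B,B'}|=o(1)$ for disjoint $B,B'$.
\end{itemize}
Then the columns $Q_B$ of the matrix $Q=\Gamma^{1/2}$ satisfy $\int|\nabla Q_B|^2=O(1)$, and
\begin{gather}
\int\sum_{B'\ni j}|Q_{B',B}|^2=O(1/n)\quad\text{for every }j\in I\smallsetminus B,\label{eq:onepoint}\\
\int\sum_{B'\cap B=\varnothing}|Q_{B',B}|^2=o(1).\label{eq:disjoint}
\end{gather}
\end{lemma}

\begin{proof}
The matrix $Q$ has the same equivariance as $\Gamma$, and $\langle Q_B,Q_{B'}\rangle=\langle\xi_B,\xi_{B'}\rangle$. The inequality of Araki and Yamagami \cite{AY} says that $A\mapsto(A^*A)^{1/2}$ is $\sqrt2$-Lipschitz in the Hilbert--Schmidt norm. Apply it to the matrix with columns $\xi_B$, written in a unitary frame that is parallel at the given point. We find that $Q$ is locally Lipschitz and $\sum_B|\nabla Q_B|^2\leq2\sum_B|\nabla\xi_B|^2$ almost everywhere. By symmetry $\int|\nabla Q_B|^2=O(1)$. In particular the entries of $Q$ lie in $W^{1,2}(M)$.

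The integral in \eqref{eq:onepoint} is the same for all $j\in I\smallsetminus B$, and its sum over $j$ is at most $l\int|\xi_B|^2$. This proves \eqref{eq:onepoint}.

For \eqref{eq:disjoint}, fix $s>0$ and a large integer $K$, and take $\Omega\subset I$ of size $K$. For $B\subset\Omega$ let $q_B$ be the vector of the entries $Q_{B',B}$ with $B'\cap\Omega=\varnothing$. Then $q_B(gy)=q_{g^{-1}B}(y)$ for $g\in\Alt(\Omega)$. By \eqref{eq:onepoint}, the left side of \eqref{eq:disjoint} equals $\int|q_B|^2+o(1)$.

Let $B_1,B_2\subset\Omega$ be disjoint. A set $B'$ that meets $\Omega$ contains a point of $\Omega\smallsetminus B_1$ or a point of $\Omega\smallsetminus B_2$. By \eqref{eq:onepoint} and the Cauchy--Schwarz inequality, such sets contribute $o(1)$ in the mean to $\langle Q_{B_1},Q_{B_2}\rangle$. Hence
\begin{equation}
\label{eq:orthogonal}
\int|\langle q_{B_1},q_{B_2}\rangle|=o(1).
\end{equation}

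Choose $x\in M$ at random, then $y$ with density $p_s(x,\cdot)$, and then $g\in\Alt(\Omega)$ with probability proportional to $p_s(x,gy)$. The pairs $(x,y)$ and $(x,gy)$ have the same distribution. The spectral theorem gives $\mathbf E|q_B(y)-q_B(x)|^2\leq2s\int|\nabla q_B|^2$, and so
\begin{equation}
\label{eq:resample}
\mathbf E|q_B(y)-q_{g^{-1}B}(y)|^2\leq8s\int|\nabla Q_B|^2 .
\end{equation}

The entropy of $g$ conditional on $(x,y)$ equals $\log(K!/2)-\int J_{\Alt(\Omega)}(x,s)\,dx$. Let $\phi K$ be the expected number of fixed points of $g$ in $\Omega$. A permutation is determined by its fixed set and its values elsewhere, so the entropy of $g$ is at most $K\log2+(1-\phi)K\log K$. By corollary \ref{corollary:block}, $\phi\to0$ as $K\to\infty$, uniformly in $n$.

Now let $B\subset\Omega$ be random and independent of $(x,y,g)$. It meets $g^{-1}B$ with probability at most $l\phi+l^2/(K-1)$. Take the expectation of the inequality
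$$|q_B(y)|^2\leq|\langle q_B(y),q_{g^{-1}B}(y)\rangle|+|q_B(y)|\,|q_B(y)-q_{g^{-1}B}(y)| .$$
When $B$ and $g^{-1}B$ are disjoint, bound the first term on the right by the sum over all disjoint pairs in $\Omega$, whose number depends only on $K$ and $l$. By \eqref{eq:orthogonal} and \eqref{eq:resample},
$$\int|q_B|^2\leq C'\big(\phi+1/K+\sqrt s\big)+o(1),$$
where $C'$ does not depend on $n$, $K$ or $s$. Let $n\to\infty$, then $K\to\infty$, and then $s\to0$.
\end{proof}

\subsection{Counting directions}

We now prove theorem \ref{theorem:main} by applying lemma \ref{lemma:diagonal} twice.

\begin{proof}
Fix $\eps\in(0,1)$ and take $k$, $\eta$ and $v_B$ from lemma \ref{lemma:gradients}. By elliptic regularity the functions $v_B$ are $C^2$ on $M^\circ$. Regard $\xi_B=\nabla v_B$ as sections of the tangent bundle, viewed as a Hermitian bundle of complex rank $d$. Its connection is unitary because the metric is K\"ahler.

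Lemma \ref{lemma:gradients}(b), applied in the directions of $\xi_{B'}$ and $\sqrt{-1}\,\xi_{B'}$, shows that $\av_B|\Gamma_{B,B'}|=o(1)$ uniformly. Almost all pairs $(B,B')$ are disjoint, and $A_n$ is transitive on the disjoint pairs. So lemma \ref{lemma:diagonal} applies with $l=k$ and $I=[n]$. The resulting matrix $Q$ has rank at most $d$.

\medskip
\noindent\textit{Step 1: the column $Q_B$ is concentrated on the sets that meet $B$ in one point.} Let $\Pi$ be the orthogonal projection onto the image of $Q$. Since $Q_B=\Pi Q_B$ and $|Q_B|\leq1$, we have $|Q_{B',B}|^2\leq\Pi_{B',B'}$. Since $\Tr\Pi\leq n$, symmetry gives for all $i\neq j$
$$\int\sum_{B'\supset\{i,j\}}\Pi_{B',B'}\leq n\binom k2\Big/\binom n2=o(1).$$
For $i\in B$ put $\nu_B(i)=\sum_{B'\cap B=\{i\}}|Q_{B',B}|^2$. The last estimate and \eqref{eq:disjoint} give
$$\int\Big(|\xi_B|^2-\sum_{i\in B}\nu_B(i)\Big)=o(1),$$
and the integrand is nonnegative. Call $i$ \textit{heavy} in $B$ at the point $x$ if $\nu_B(i)\geq\eta/2k$ there. By lemma \ref{lemma:gradients}(c), each $B$ has a heavy element outside a set of measure $7\eps+o(1)$.

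\medskip
\noindent\textit{Step 2: most indices are often heavy.} Call $i$ \textit{active} at $x$ if it is heavy in at least a fraction $\eps$ of the sets $B\ni i$. Let $\beta(x)$ be the fraction of inactive indices. The sets $B$ that consist of inactive indices form a fraction $\beta^k-o(1)$ of all sets. Those among them that have a heavy element form a fraction at most $k\eps$ of all sets. Hence $\int\beta^k\leq(k+7)\eps+o(1)$. By symmetry, each index is active outside a set of measure $\eps_1+o(1)$, where $\eps_1=((k+7)\eps)^{1/k}$.

Choose $r$ with $(1-\eps)^r\leq\eps$ and disjoint $(k-1)$-element sets $R_1,\ldots,R_r$. Let $I$ be the complement of their union, and let $i\in I$. Consider the set of points at which $i$ is heavy in none of the sets $R_j\cup\{i\}$. By symmetry its measure does not depend on the choice of the $R_j$. Averaging over this choice, we see that the measure is at most $\eps_1+\eps+o(1)$.

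\medskip
\noindent\textit{Step 3: one vector for each index.} Let $z_{ij}$ be the vector of the entries $Q_{B',R_j\cup\{i\}}$ with $B'\subset I$. By \eqref{eq:onepoint}, $|z_{ij}|^2$ is at least $\nu_{R_j\cup\{i\}}(i)$ minus an error that is $o(1)$ in the mean. So $\max_j|z_{ij}|^2\geq\eta/4k$ outside a set of measure $\eps_1+\eps+o(1)$.

If $b_1,\ldots,b_r$ are independent and uniform in $[0,1]$, then $|\sum_jb_jz_{ij}|<\eps\max_j|z_{ij}|$ with probability at most $2\eps$, as one sees by varying only the coefficient of the longest vector. We can therefore fix constants $b_j$ such that $z_i=\sum_jb_jz_{ij}$ satisfies
\begin{equation}
\label{eq:long}
|z_i|\geq\eta':=\eps\sqrt{\eta/4k}\quad\text{outside a set of measure }\eps_1+3\eps+o(1).
\end{equation}
By symmetry the same constants work for all $i\in I$.

The $z_i$ are bounded sections of a trivial bundle, with $\int|\nabla z_i|^2=O(1)$ and with an $\Alt(I)$-equivariant Gram matrix. By \eqref{eq:disjoint}, the part of $z_i$ on the sets $B'\not\ni i$ tends to zero in the mean square. By \eqref{eq:onepoint}, so does the part of $z_{i'}$ on the sets $B'\ni i$ when $i'\neq i$. Hence $\int|\langle z_i,z_{i'}\rangle|=o(1)$, and lemma \ref{lemma:diagonal} applies to the $z_i$ with $l=1$.

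\medskip
\noindent\textit{Step 4: the rank.} Let $Z$ be the square root of the Gram matrix of the $z_i$. These vectors lie in a coordinate projection of the image of $Q$, so $\rk Z\leq d$. By \eqref{eq:disjoint}, the off-diagonal part $Z'$ of $Z$ satisfies $\int|Z'|_{HS}^2=o(n)$.

Let $N(x)$ be the number of indices with $Z_{ii}(x)\geq\eta'/2$. The $i$-th column of $Z$ has length $|z_i|$, so \eqref{eq:long} gives $\int N\geq(1-\eps_1-3\eps-o(1))n$. A vector $u\in\ker Z$ supported on these indices satisfies $|Z'u|\geq\eta'|u|/2$. Such vectors therefore form a space of dimension at most $4|Z'|_{HS}^2/\eta'^2$. Thus
$$d\geq\int\big(N-4|Z'|_{HS}^2/\eta'^2\big)\geq(1-\eps_1-3\eps-o(1))\,n .$$
Since $k$ is an absolute constant, $\eps_1\to0$ as $\eps\to0$. So $d/n\to1$.
\end{proof}

\section{Klein's Resolvent Problem}
\label{section:klein}

\subsection{Formulation}

Let $\mathbf z$ be an algebraic function on an irreducible complex variety $X$, and let $E$ be the Galois extension of $K=\C(X)$ generated by all its values. As in \cite{Bur}, $\mathbf z$ is \textit{rationally induced} from an algebraic function $\mathbf w$ on a variety $Y$ if, on a Zariski open set, its values are among those of $R(x,\mathbf w(r(x)))$ for some rational map $r$ from $X$ to $Y$ and some rational function $R$.

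\begin{definition}
The \textbf{essential dimension} $\ed(\mathbf z)$ is the least transcendence degree over $\C$ of a field $F$, $\C\subset F\subset E$, which is stable under $\Gal(E/K)$ and on which this group acts faithfully.
\end{definition}

This is the invariant introduced in \cite{BR}. We recall why it bounds the number of parameters.

\begin{lemma}
\label{lemma:fields}
If $\mathbf z$ is rationally induced from an algebraic function on $Y$, then $\ed(\mathbf z)\leq\dim Y$.
\end{lemma}

\begin{proof}
Let $K_0\subset K$ be the function field of the closure of $r(X)$, and let $E_0$ be the Galois extension of $K_0$ generated by the values of $\mathbf w\circ r$. Then $E\subset KE_0$, and restriction identifies $\Gal(KE_0/K)$ with $\Gal(E_0/E_0\cap K)$. So the field $F=E\cap E_0$ is stable under $\Gal(E/K)$ and satisfies $KF=E$. The action on $F$ is therefore faithful.
\end{proof}

The universal algebraic function is defined by $\mathbf z^n+x_1\mathbf z^{n-1}+\ldots+x_n=0$. Its essential dimension is $\ed(S_n)$, and it becomes $\ed(A_n)$ when the square root of the discriminant is adjoined to $K$. In both cases $E=\C(z_1,\ldots,z_n)$.

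\subsection{From algebra to geometry}

We use the following results on singular K\"ahler metrics. Part (a) is due to Eyssidieux, Guedj and Zeriahi \cite{EGZ}. Part (b) is a special case of the theorem of Guo, Song and Sturm \cite[Theorem 1.1]{GSS}, which extends earlier work including \cite{Sze}. Part (c) is due to Sturm; see \cite[section 2.1]{Sze}.

\begin{theorem}
\label{theorem:metrics}
Let $X$ be a normal projective variety of dimension $d$ with log terminal singularities. Let $\vartheta$ be a positive multiple of the restriction of a Fubini--Study form. Let $dV$ be the volume form defined by a smooth Hermitian metric on a Cartier multiple of $K_X$, normalized to have mass $\int_X\vartheta^d$.
\begin{itemize}
\item[(a)] There is a unique positive current $\omega=\vartheta+dd^c\varphi$ with bounded $\varphi$ and $\omega^d=dV$. It is a K\"ahler metric on $X_{\mathrm{reg}}$.
\item[(b)] If $\Ric\omega\geq-\omega$, then the metric completion of $(X_{\mathrm{reg}},\omega)$, with the volume measure extended by zero, is a compact $\mathrm{RCD}(-1,2d)$ space.
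\item[(c)] The complement of $X_{\mathrm{reg}}$ in the completion has zero capacity.
\end{itemize}
\end{theorem}

For $n\geq5$ let $\rc(n)$ be the least dimension of a rationally connected variety on which $A_n$ acts faithfully by birational transformations. By equivariant resolution of singularities one may take the variety to be smooth and projective and the action to be regular.

\begin{theorem}
\label{theorem:rc}
We have $\rc(n)\geq n-o(n)$.
\end{theorem}

\begin{proof}
We first reduce to a Fano variety, as in \cite{Pro1}. Take a smooth projective variety that realizes $\rc(n)$. The equivariant minimal model program \cite{BCHM,Pro2} replaces it by an equivariant Mori fibre space with terminal singularities. The base is rationally connected and has smaller dimension, so the simple group $A_n$ acts trivially on it. Hence $A_n$ acts faithfully on a general fibre $X$, which is a terminal Fano variety of dimension $d$ with $1\leq d\leq\rc(n)$.

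Embed $X$ by a multiple of $-K_X$ and choose an invariant Hermitian product on the space of sections. This gives an invariant metric on $-K_X$. Let $\vartheta$ be its curvature and $dV$ its normalized volume form. The metric $\omega$ of theorem \ref{theorem:metrics} is invariant by uniqueness, and $\Ric\omega=\vartheta\geq0$.

Part (b) applies to $\lambda\omega$ for every $\lambda>0$. So the completion of $(X_{\mathrm{reg}},\omega)$ satisfies $\mathrm{RCD}(-\lambda,2d)$ for every $\lambda>0$, and hence $\mathrm{RCD}(0,2d)$. With its measure normalized it is an admissible space, and the action extends to it. Now apply theorem \ref{theorem:main}.
\end{proof}

\begin{remark}
In particular, the largest $n$ for which $S_n$ embeds in the Cremona group of rank $d$, or acts faithfully on a Fano variety of dimension $d$, is $d+o(d)$. (The lower bound comes from permutations of the coordinates of $\mathbf P^d$.) Esser, Ji and Moraga \cite{EJM} obtained an upper bound quadratic in $d$. The bound $n\leq4d+1$ follows from the estimate of Koll\'ar and Zhuang \cite{KZ} for the rank of abelian groups.
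\end{remark}

\subsection{The universal algebraic function}

\begin{theorem}
\label{theorem:universal}
For every $\gamma>0$ and all large $n$, the universal algebraic function of degree $n$ is not rationally induced from any variety of dimension less than $(1-\gamma)n$, even after the square root of the discriminant is adjoined. Moreover,
$$\lim_{n\to\infty}\frac{\ed(S_n)}n=\lim_{n\to\infty}\frac{\ed(A_n)}n=1 .$$
\end{theorem}

\begin{proof}
A field between $\C$ and $\C(z_1,\ldots,z_n)$ is the function field of a unirational, and hence rationally connected, variety. So $\rc(n)\leq\ed(A_n)\leq\ed(S_n)$. For $n\geq5$ the group $S_n$ acts faithfully on the field generated by the cross-ratios of the $z_i$, so $\ed(S_n)\leq n-3$ \cite{BR}. It remains to apply theorem \ref{theorem:rc} and lemma \ref{lemma:fields}.
\end{proof}

\begin{remark}
\label{remark:limit}
The equations $\sum z_i=\sum z_i^2=\ldots=\sum z_i^j=0$ define a smooth Fano variety in $\mathbf P^{n-1}$ as long as $j(j+1)/2<n$ \cite{EJM}. So $\rc(n)\leq n-\sqrt{2n}+O(1)$, and the error term in theorem \ref{theorem:rc} has order at least $\sqrt n$. A proof that $\ed(S_n)=n-3$ must therefore use more than rational connectedness.
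\end{remark}

\section{Local version}
\label{section:local}

The local obstruction of \cite[Theorem 20]{Bur} comes from abelian local monodromy. Theorem \ref{theorem:rc} and a standard valuation argument give an obstruction that comes from alternating local monodromy.

\begin{theorem}
\label{theorem:local}
Let $\mathbf z$, $K$ and $E$ be as in section \ref{section:klein}, and let $m\geq5$. Suppose that a subgroup $A_m\subset\Gal(E/K)$ acts regularly on a variety with function field $E$ and fixes a smooth point of it. Then $\ed(\mathbf z)\geq\rc(m)\geq m-o(m)$.
\end{theorem}

\begin{proof}
Let $V$ be the tangent space at the fixed point. The action is linear in suitable formal coordinates, so the substitution $f(v)\mapsto f(\tau v)$ embeds $E$ equivariantly in $\C(V)((\tau))$, where the group fixes $\tau$.

Let $F\subset E$ be a field that realizes $\ed(\mathbf z)$. The $\tau$-adic valuation restricts to an invariant valuation of $F$. Its residue field $F'$ embeds equivariantly in $\C(V)$ and has transcendence degree at most $\ed(\mathbf z)$. The kernel of the action of $A_m$ on $F'$ is the inertia group. It is cyclic, because the valuation is discrete or trivial and the residue characteristic is zero. As $A_m$ is simple and nonabelian, the kernel is trivial. So $F'$ is the function field of a unirational variety with a faithful action of $A_m$, and its transcendence degree is at least $\rc(m)$.
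\end{proof}

\section{A generic algebraic function keeps almost all its parameters}
\label{section:generic}

A generic algebraic function of $k$ variables and degree $n\geq2k$ needs exactly $k$ parameters \cite[Theorem 23]{Bur}. For smaller $n$, abelian monodromy cannot detect more than $n/2$ parameters. The next theorem gives the leading term for all $k$ and $n$.

\begin{theorem}
Let $k\geq4$ and $n\geq5$, and let $L$ be a finite-dimensional space of polynomials on $\C^k$ that includes all polynomials of degree at most one. For $(f_1,\ldots,f_n)$ in a nonempty Zariski open subset of $L^n$, the function defined by $\mathbf z^n+f_1(x)\mathbf z^{n-1}+\ldots+f_n(x)=0$ satisfies
$$\rc(\min(k+1,n))\leq\ed(\mathbf z)\leq\min(k,n).$$
In particular $\ed(\mathbf z)=(1-o(1))\min(k,n)$ as $\min(k,n)\to\infty$.
\end{theorem}

\begin{proof}
For the upper bound take $F$ to be the field generated over $\C$ by the $n$ roots.

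Put $m=\min(k+1,n)$. The monic polynomials with one root of multiplicity $m$ and all other roots simple form a smooth locally closed subvariety $D\subset\C^n$ of codimension $m-1\leq k$. Since $L$ contains the constants, the variety $\{(f,x)\in L^n\times\C^k\mid f(x)\in D\}$ is smooth. Its projection to $L^n$ is a submersion at $(f,x)$ exactly when $f:\C^k\to\C^n$ is transversal to $D$ at $x$. Such pairs exist, even with $f$ affine linear, and a smooth morphism is open. So a generic $f$ meets $D$ transversally at some point $x^\circ$. We may also assume that the discriminant of the equation is not identically zero.

Let $Z\subset\C^k\times\C^n$ be the set of points $(x,z_1,\ldots,z_n)$ such that $z_1,\ldots,z_n$ are the roots of the equation at $x$. It is the fibre product of $f$ and the map that sends roots to coefficients. Take a point $z^\circ\in Z$ over $x^\circ$ with $z_1=\ldots=z_m$. At these roots the image of the differential of the second map contains the tangent space of $D$. So the two maps are transversal, and $Z$ is smooth of dimension $k$ at $z^\circ$.

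The unique component of $Z$ through $z^\circ$ is finite over $\C^k$ and dominates it, so its function field is $E$. The group $A_m$ that permutes $z_1,\ldots,z_m$ fixes $z^\circ$ and therefore preserves this component. It acts faithfully on it, because the roots are generically distinct. Theorem \ref{theorem:local} gives $\ed(\mathbf z)\geq\rc(m)$.
\end{proof}

\end{document}
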